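\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\id}{id}
\newcommand{\TrL}{\operatorname{Tr}^{\mathrm L}}
\newcommand{\TrR}{\operatorname{Tr}^{\mathrm R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
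\newcommand{\ot}{\otimes}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Hodge Theory and Rigidity for Quantum Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B37, 18M40, 46L67, 16E40, 22E41}

\begin{abstract}
Let $G_q$ be the deformation of a simply connected compact semisimple Lie group
$G$, where $q>0$ and $q\ne1$. We prove a Hodge theorem for the deformation
cohomology of every tracial (for instance, dimension preserving) unitary tensor
functor on $\Rep G_q$, and a Matsushima formula for it in all degrees. If $G$ has
no factor $\mathrm{SU}(2)$ or $\mathrm{SU}(3)$, it follows that these functors obey
Ocneanu rigidity, although $\Rep G_q$ has infinitely many simple objects. Only
finitely many compact quantum groups of Kac type are then monoidally equivalent to
$G_q$. Each of them is rigid as a bialgebra and is defined over a number field. For
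$n>N\ge4$ there are only finitely many compact quantum groups of Kac type with the
fusion rules of $\mathrm{SU}(N)$ and an $n$-dimensional fundamental representation.
The main tool is the monodromy of a Knizhnik--Zamolodchikov equation with two
complex conjugate poles.
\end{abstract}

\maketitle

\section{Introduction}

In his work on Tannaka--Krein duality Woronowicz \cite{Wo} raised the problem of
finding all compact quantum groups with the representation theory of
$\mathrm{SU}(N)$. Once the tensor category is fixed, this is the problem of
classifying its unitary fibre functors. For $\mathrm{SU}_q(2)$ it was solved in
\cite{BDV}. For $\mathrm{SU}_q(N)$ the functors with the classical dimension
function were classified by Neshveyev and Yamashita \cite{NY}. In both cases
continuous families occur.

The situation for finite quantum groups is quite different. There are only finitely
many semisimple Hopf algebras of each dimension \cite{St}, and by Ocneanu rigidity a
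tensor functor between fusion categories cannot be deformed \cite{ENO}. Both results
rest on the vanishing of a deformation cohomology, obtained by averaging. No such
average exists for a Drinfeld--Jimbo quantum group $G_q$. Here the cohomology of
fibre functors was computed in rank one from an explicit resolution, see \cite{CHT}
and \cite{Bi2}. In higher rank, Arano's property~(T) \cite{Ar} controls degree one of
the cohomology introduced by Popa, Shlyakhtenko, and Vaes \cite{PSV}. Deformations
of tensor functors, however, live in degree two.

We treat all degrees and all Lie types. The functors we consider are the
\emph{tracial} ones. Among fibre functors these are the ones of largest possible
dimension, and they correspond to the quantum groups of Kac type. Our model is the
Hodge theory of Heckenberger and Sch\"uler \cite{HS}. They expressed the
Laplace--Beltrami operator of a bicovariant calculus through central elements, and
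in type A they identified the de Rham cohomology with its kernel.
Theorem~\ref{t-hodge} below identifies the deformation cohomology of a tracial
functor with the kernel of a Laplace operator built from central elements. It also
gives a formula for the Betti numbers, of the kind found by Matsushima \cite{Ma}
for cocompact lattices. Theorem~\ref{t-rigid} is the resulting rigidity and
finiteness theorem, and Corollary~\ref{c-sun} applies it to Woronowicz' problem.

The argument follows the classical one for lattices. We use the classification of
cohomological unitary representations \cite{En,VZ} and Weil's passage from vanishing
to open orbits \cite{We}. The description of deformation cohomology in a Drinfeld
centre is taken from \cite{GHS,FGS}. To reach the classical theory we use monodromy,
in the tradition of \cite{Dr,KL}; a related equation was applied to quantum
symmetric pairs in \cite{DNTY}. A comparison of quantum and classical unitarity for
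simple modules was obtained by another method in \cite{Ar}. We need a comparison
which also preserves all extension groups.

Two questions are not settled here. We do not prove rigidity for $\mathrm{SU}(3)$,
and we do not decide for which $G$ and $q$ a fibre functor of Kac type exists.

Section~\ref{s-prelim} contains the definitions and the quoted results, and
Section~\ref{s-main} the statements. The monodromy functor is constructed in
Section~\ref{s-mono}. In Section~\ref{s-cas} we compute the Casimir operators on its
image and prove Theorem~\ref{t-hodge}. Rigidity is proved in Section~\ref{s-proof}.

We use the following notation. The ground field is $\C$. The group $G$ is compact,
simply connected, and semisimple, with maximal torus $T$, complexified Lie algebra
$\g$, and set of simple roots $\Pi$. We assume throughout that
\[
q=e^{\pi i\hbar},\qquad \hbar\in i\mathbb{R},\quad\hbar\ne0 .
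\]
Let $\{x_a\}$ be an orthonormal basis of $i\operatorname{Lie}(G)$ for the standard
invariant form, and let $t=\sum_a x_a\ot x_a$. The simple module of highest weight
$\lambda$ is $V_\lambda$, and $U$ is the direct sum of the fundamental modules
$U_\alpha$, $\alpha\in\Pi$. For $I\subseteq\Pi$ let $G_I$ be the connected subgroup
of $G$ which contains $T$ and has simple roots $I$. Let $n_I$ be the number and
$\mu_I$ the sum of the positive roots which are not roots of $G_I$. The symbol
$H^k(G_I)$ denotes the de Rham cohomology of the manifold $G_I$. Associativity
morphisms and the tensor structures of functors are mostly suppressed.

\section{Preliminaries}\label{s-prelim}

For C*-tensor categories and compact quantum groups we refer to \cite{NT}.

\subsection*{The Drinfeld category}
Let $\CC=\Rep G_q$. By \cite{Dr,KL}, see \cite[Chapter~4]{NT}, this braided
C*-tensor category is unitarily equivalent to the category of finite dimensional
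unitary $G$-modules with the Knizhnik--Zamolodchikov (KZ) associator and the
braiding $\beta=\Sigma q^t$, where $\Sigma$ is the flip. We identify the two.
Standard solutions of the conjugate equations for $V\in\CC$ define left and right
partial traces $\TrL_V$ and $\TrR_V$, and the quantum dimension $\dim_qV$.

\subsection*{Tracial functors and their cohomology}
Let $\EE\ne0$ be a C*-tensor category with direct sums, subobjects, and finite
dimensional morphism spaces. Its unit $\one$ need not be simple. Let
$F\colon\CC\to\EE$ be a unitary tensor functor. The images of the standard solutions
define partial traces $\TrL_{FV}$ and $\TrR_{FV}$ in $\EE$. We call $F$
\emph{tracial} if there is a faithful positive functional $\tau$ on $\End(\one)$
such that
\begin{equation}\label{e-tracial}
\tau\bigl(\TrL_{FV}\varphi\bigr)=\tau\bigl(\TrR_{FV}\varphi\bigr)
\qquad\text{for all } V\in\CC,\ \varphi\in\End(FV).
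\end{equation}
If $\one$ is simple, this says that $F$ preserves standard solutions, or
equivalently intrinsic dimensions. In particular a fibre functor is tracial if and
only if $\dim FV=\dim_qV$ for all $V$, that is, if and only if the associated compact
quantum group $\mathbb G$ is of Kac type.

Let $C^k(F)$ be the space of natural endomorphisms of $FX_1\ot\cdots\ot FX_k$. The
\emph{deformation cohomology} (Davydov--Yetter cohomology) $H^k(F)$ is defined by
the differential
\[
(\dd f)_{X_0,\dots,X_k}=1\ot f_{X_1,\dots,X_k}
+\sum_{j=1}^{k}(-1)^jf_{\dots,X_{j-1}\ot X_j,\dots}
+(-1)^{k+1}f_{X_0,\dots,X_{k-1}}\ot1 .
\]
For a fibre functor we have $C^k(F)=(\OO(\mathbb G)^{\ot k})^*$, and $H^k(F)$ is the
Hochschild cohomology $\Ext^k_{\OO(\mathbb G)}(\C,\C)$.

The space $\Hom(FX,\one)$ has the scalar product $\tau(\xi\eta^*)$. For $V\in\CC$ we
define an operator on it by
\begin{equation}\label{e-zxi}
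z_V\xi=\TrR_{FV}\bigl((1\ot\xi)F(\beta_{X,V})\bigr).
\end{equation}
The elements of $\Omega^k(F)=\Hom(F(\Lambda^k\g),\one)$ are called
\emph{$k$-forms}. Here $\Lambda^k\g$ is the ordinary exterior power, regarded as an
object of $\CC$. A form is \emph{harmonic} if it is annihilated by the
\emph{Laplace operator}
\[
L=\sum_{\alpha\in\Pi}(z_{U_\alpha}-\dim_qU_\alpha)^*(z_{U_\alpha}-\dim_qU_\alpha).
\]

\subsection*{Yetter--Drinfeld modules}
A \emph{Yetter--Drinfeld module} is an algebraic direct sum $M$ of objects of $\CC$
with a half-braiding. This is a natural family of isomorphisms
$c_V\colon V\ot M\to M\ot V$, $V\in\CC$, such that
\begin{equation}\label{e-half}
c_{V\ot W}=(c_V\ot1)(1\ot c_W).
\end{equation}
These modules form an abelian category $\ZZ$. The forgetful functor has the left
adjoint $P(Y)=\bigoplus_\lambda V_\lambda\ot Y\ot V_\lambda^*$. Since $\CC$ is
semisimple, every $P(Y)$ is projective.

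We call $M$ \emph{admissible} if every $V_\lambda$ has finite multiplicity in $M$.
An admissible module is \emph{unitary} if it has a $G$-invariant scalar product for
which all $c_V$ are unitary. Orthogonal complements of submodules are then
submodules, so $M$ is a direct sum of simple unitary modules.

The \emph{Casimir operators}
\begin{equation}\label{e-cas}
z_V=\TrL_V(\beta_{M,V}\,c_V)=\TrR_V(c_V\,\beta_{M,V})
\end{equation}
are natural endomorphisms of the identity functor of $\ZZ$. (The two expressions
agree because conjugation by $\beta$ turns a left partial trace into a right one.)
They define an action of the complexified representation ring $\RR$, which is a
polynomial ring in the classes of the $U_\alpha$. Let $\m_q\subset\RR$ be the kernel
of $\dim_q$. It is the annihilator of the trivial module $\one$.

The matrix entries of the operators $\beta_{M,V}c_V$ identify $\ZZ$ with the category
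of equivariant modules over the braided coordinate algebra $\mathcal B$ of $G_q$.
This algebra is the locally finite part of $U_q(\g)$, its centre is $\RR$, and
$P(V)\cong\mathcal B\ot V$. It is known that $\mathcal B$ is noetherian and that the
multiplicity space of $W$ in $\mathcal B$ is $\RR$-free of rank $\dim W^T$. See
\cite[Chapter~7]{Jo}, and \cite{VY} for all $q$ which are not roots of unity. Hence:
\begin{itemize}
\item[(Q1)] finitely generated objects of $\ZZ$ are noetherian;
\item[(Q2)] $\Hom_G(W,P(V))$ is $\RR$-free of rank $\dim\Hom_T(W,V)$ for
$V,W\in\CC$.
\end{itemize}

\subsection*{Harish-Chandra modules}
Let $\HH$ be the category of $(\g\oplus\g,G)$-modules, where $G$ is embedded
diagonally. These are the Harish-Chandra modules of the complexification of $G$. Such
a module is \emph{unitary} if it has a scalar product with $(x_a,0)^*=(0,x_a)$ for
all $a$. The modules
\[
Q(V)=\UU(\g\oplus\g)\ot_{\UU(\g)}V\cong\UU(\g)\ot V,\qquad V\in\CC,
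\]
are projective and noetherian. The space $\Ext^k_\HH(\C,M)$ is the relative Lie
algebra cohomology of $M$. Let $Z$ be the centre of $\UU(\g\oplus0)$ and $\m_1$ its
augmentation ideal. We use four classical theorems.
\begin{itemize}
\item[(C1)] $Z$ is a polynomial ring in $|\Pi|$ variables, and $\Hom_G(W,Q(V))$ is
$Z$-free of rank $\dim\Hom_T(W,V)$, see \cite{Ko1}.
\item[(C2)] Suppose that the centre of $\UU(\g)$ acts locally finitely on a
$\g$-module $N$, with integral infinitesimal characters. Then the same holds for
$V\ot N$, $V\in\CC$, see \cite{Ko2}.
\item[(C3)] If $M$ is simple and unitary, and the quadratic Casimir elements of both
copies of $\g$ act by zero, then $\Ext^k_\HH(\C,M)\cong\Hom_G(\Lambda^k\g,M)$, see
\cite[II.3.1]{BW}.
\item[(C4)] The simple unitary modules with nonzero cohomology form a family $A_I$,
$I\subseteq\Pi$, with $A_\Pi=\C$. The module $A_I$ contains $V_{\mu_I}$, and
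$\Ext^k_\HH(\C,A_I)\cong H^{k-n_I}(G_I)$, see \cite{En,VZ}.
\end{itemize}

\section{Main Results}\label{s-main}

Let $n(G)=\min\{n_I\mid I\ne\Pi\}$. For semisimple $G$ this is the minimum over the
simple factors, and for simple $G$ it has the following values:
\[
\begin{array}{c|cccccccc}
G&A_r&B_r,\,C_r&D_r&G_2&F_4&E_6&E_7&E_8\\ \hline
n(G)&r&2r-1&2r-2&5&15&16&27&57
\end{array}
\]
Here $r\ge2$ in types B and C, and $r\ge4$ in type D.

\begin{theorem}\label{t-hodge}
Let $F\colon\Rep G_q\to\EE$ be a tracial unitary tensor functor.

{\rm(a)} $H^k(F)$ is isomorphic to the space of harmonic $k$-forms.

{\rm(b)} There are integers $m_I$ with $0\le m_I\le\dim\Hom(FV_{\mu_I},\one)$ such
that
\begin{equation}\label{e-mats}
H^k(F)\cong\bigoplus_{I\subseteq\Pi}H^{k-n_I}(G_I)^{\oplus m_I}
\qquad\text{for all }k .
\end{equation}
In particular $H^k(F)\cong H^0(F)\ot H^k(G)$ for $k<n(G)$.

{\rm(c)} The map $H^k(\id_\CC)\to H^k(F)$ induced by $F$ is injective for all $k$.
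\end{theorem}

In Section~\ref{s-proof} we show that the tensor functors, unitary or not, which send
$U$ to a given object $E$ are parametrised by an affine scheme $\XX_E$ of finite type.

\begin{theorem}\label{t-rigid}
Suppose that no simple factor of $G$ is isomorphic to $\mathrm{SU}(2)$ or
$\mathrm{SU}(3)$.

{\rm(a)} Every tracial unitary tensor functor $F\colon\Rep G_q\to\EE$ satisfies
$H^1(F)=H^2(F)=0$, and its isomorphism class is Zariski open in $\XX_{FU}$. For each
$E\in\EE$ there are, up to unitary monoidal isomorphism, only finitely many such
functors with $FU\cong E$.

{\rm(b)} For each $n$ there are, up to equivalence, only finitely many semisimple
module C*-categories over $\Rep G_q$ with $n$ simple objects and tracial action
functor.

{\rm(c)} Up to isomorphism, only finitely many compact quantum groups $\mathbb G$ of
Kac type are monoidally equivalent to $G_q$. For each of them the Hopf algebra
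$\OO(\mathbb G)$ is defined over a number field, and all its first order deformations
as a bialgebra are trivial.
\end{theorem}

\begin{corollary}\label{c-sun}
Let $n>N\ge4$. Up to isomorphism there are only finitely many compact quantum groups
of Kac type with the fusion rules of $\mathrm{SU}(N)$ whose fundamental
representation has dimension $n$.
\end{corollary}

\begin{remarks}
(i) For $F=\id_\CC$ the forms are the $G$-invariant functionals on $\Lambda\g$, and
all of them are harmonic. This parallels the equality of harmonic and coinvariant
forms in \cite{HS}.

(ii) The assumption $q\ne1$ is essential. Twisting $G$ by $2$-cocycles on the dual of
$T$ gives continuous families of Kac type when the rank is at least two. For the same
reason Corollary~\ref{c-sun} fails for $n=N$. The same twists of $G_q$ show that
Theorem~\ref{t-rigid}(a) fails for functors which are not tracial.

(iii) Fibre functors on $\Rep\mathrm{SU}_q(2)$ correspond to non-degenerate bilinear
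forms $b$ with $\operatorname{tr}(b^{-1}b^t)=-q-q^{-1}$, see \cite{Bi1}. For
$q+q^{-1}=2m\ge4$ the symplectic form on $\C^{2m}$ gives a tracial functor which is
not isolated among all fibre functors. So factors $\mathrm{SU}(2)$ have to be
excluded in Theorem~\ref{t-rigid}(a). For $G=\mathrm{SU}(3)$ formula \eqref{e-mats}
gives $\dim H^2(F)=m_{\{\alpha_1\}}+m_{\{\alpha_2\}}$. We do not know whether this
number is always zero.
\end{remarks}

\section{Monodromy of Harish-Chandra modules}\label{s-mono}

Let $M\in\HH$ be admissible and $V\in\CC$. On $V\ot M$ we have the operators
\[
t^+=\sum_ax_a\ot(x_a,0),\qquad t^-=\sum_ax_a\ot(0,x_a),\qquad t=t^++t^- .
\]
They commute with $G$, so they preserve the isotypic components of $V\ot M$. These
are finite dimensional, and all differential equations below are read on them.
Consider
\begin{equation}\label{e-kz}
f'(z)=\hbar\Bigl(\frac{t^+}{z-i}+\frac{t^-}{z+i}\Bigr)f(z).
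\end{equation}
The operator $\hbar t$ is diagonalisable with purely imaginary eigenvalues, so no two
of them differ by a nonzero integer. Hence there is a unique function $S(z)$,
holomorphic for $1<|z|\le\infty$ with $S(\infty)=1$, such that $S(z)z^{\hbar t}$ is a
fundamental solution. Let $f_\pm$ be the fundamental solutions on the real line with
$f_\pm(x)=S(x)|x|^{\hbar t}$ for $\pm x>1$. We put
\[
C_V=f_+^{-1}f_-,\qquad c_V=\Sigma\,C_V\colon V\ot M\to M\ot V .
\]
By uniqueness of $S$, the maps $c_V$ are natural in $V$ and in $M$.

Continuation of $f_+$ along a large upper or lower semicircle gives $f_-q^{t}$ or
$f_-q^{-t}$, respectively. Therefore the monodromy group of $f_-$ is generated by
$q^{\pm t}C_V$, and
\begin{equation}\label{e-mon}
\beta_{M,V}\,c_V=q^tC_V\ \text{ is the monodromy of $f_-$ around } i .
\end{equation}

\begin{proposition}\label{p-half}
The family $(c_V)$ is a half-braiding on $M$.
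\end{proposition}

\begin{proof}
We argue as in Drinfeld's proof of the pentagon equation \cite{Dr}. On
$V\ot W\ot M$ consider the integrable KZ system
\begin{equation}\label{e-kz2}
\dd f=\hbar\Bigl(t_{12}\frac{\dd(y-x)}{y-x}
+\sum_\pm t^\pm_{13}\frac{\dd x}{x\mp i}
+\sum_\pm t^\pm_{23}\frac{\dd y}{y\mp i}\Bigr)f .
\end{equation}
It is regular on the real half-plane $x<y$. Blowing up the point $(\infty,\infty)$ of
$\mathbb P^1\times\mathbb P^1$ compactifies this half-plane to a hexagon. Think of
$V$, $W$, and $M$ as placed at $x$, $y$, and $0$. Then the corners are, in cyclic
order, the asymptotic zones
\[
(VW)M,\quad M(VW),\quad (MV)W,\quad (VM)W,\quad V(MW),\quad V(WM).
\]
The system has logarithmic poles along the sides. Up to sign, each residue is $\hbar$
times a sum of operators $t_{jk}$, so its spectrum is purely imaginary. Thus each
corner carries a unique fundamental solution with the asymptotics prescribed by its
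bracketing. For the first corner this is
$(y-x)^{\hbar t_{12}}|y|^{\hbar(t_{13}+t_{23})}$.

The ratio of the solutions at two adjacent corners is computed by the equation
induced on the side between them. On the sides $x=y$, $y=+\infty$, and $x=-\infty$
this is \eqref{e-kz} for $V\ot W$, for $V$, and for $W$, respectively. These sides
give $c_{V\ot W}$, $c_V\ot1$, and $1\ot c_W$. On the other three sides $x$ and $y$
are both infinite, the coordinate is $x/y$, and the poles $\pm i$ have merged. The
induced equation is the three point KZ equation, so these sides give the associators
for the orders $MVW$, $VMW$, and $VWM$. The product of the six ratios around the
hexagon is the identity. This is \eqref{e-half} with its associators.
\end{proof}

We denote the resulting Yetter--Drinfeld module by $\Psi M$. The functor $\Psi$ does
not change the underlying $G$-module. Hence it is exact and faithful. Clearly
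$\Psi\C=\one$.

We say that an admissible module $M\in\HH$ has \emph{real exponents} if $t^+$ and
$t^-$ have only real eigenvalues on $\g\ot M$. This property passes to subquotients
and finite direct sums.

\begin{proposition}\label{p-sub}
Suppose that $M$ and $M'$ have real exponents.

{\rm(i)} $M$ and $\Psi M$ have the same submodules.

{\rm(ii)} $\Hom_\HH(M,M')=\Hom_\ZZ(\Psi M,\Psi M')$.

{\rm(iii)} If $\Psi M$ is unitary, then so is $M$.
\end{proposition}

\begin{proof}
(i) Submodules of $M$ are submodules of $\Psi M$ by naturality. Conversely, let $N$
be a submodule of $\Psi M$. Let $X$ be an isotypic component of $\g\ot M$, and put
$Y=X\cap(\g\ot N)$ and $p=\dim Y$. The space $Y$ is stable under $t$ and $C_\g$, and
therefore under the monodromy group. Let $\eta$ span the line
$\Lambda^pY\subseteq\Lambda^pX$, and put $v(z)=(\Lambda^pf_-(z))\eta$. This function
solves \eqref{e-kz} in $\Lambda^pX$, where $t^\pm$ act as derivations and still have
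real eigenvalues. Continuation along any loop multiplies $v$ by a scalar.

The spectrum of $\hbar t^+$ is purely imaginary. So near $i$ we can write
$v(z)=H(z)(z-i)^{\hbar t^+}\eta'$ with $H$ holomorphic and invertible, and $\eta'$ is
an eigenvector of $q^{2t^+}$. Since $t^+$ has real spectrum and $q\ne1$ is positive,
$t^+$ is a polynomial in $q^{2t^+}$. Hence $t^+\eta'=a\eta'$ with $a$ real, and
$(z-i)^{-\hbar a}v(z)$ is holomorphic at $i$. In the same way we find a real number
$b$ at $-i$. Thus
\[
w(z)=(z-i)^{-\hbar a}(z+i)^{-\hbar b}v(z)
\]
is entire.

We have $t\eta=\gamma\eta$ with $\gamma$ real, so near infinity
$v(z)=(-z)^{\hbar\gamma}(\Lambda^pS(z))\eta$. Purely imaginary powers are bounded on
sectors of finite angle. Therefore $w$ is bounded, and hence constant. Letting
$z\to-\infty$ shows that $w\in\C\eta$. Consequently $v$ takes its values in $\C\eta$,
and by \eqref{e-kz} the vector $\eta$ is an eigenvector of $t^+$ and of $t^-$. This
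means that $t^\pm Y\subseteq Y$.

We have shown that $\g\ot N$ is stable under $t^\pm$. The operators
$\operatorname{ad}x_a$ are linearly independent, so $N$ is stable under all $(x_a,0)$
and $(0,x_a)$.

(ii) Apply (i) to the graph of a morphism, which is a submodule of
$\Psi(M\oplus M')$.

(iii) Let $M^h$ be the $G$-finite conjugate dual of $M$. We let $(x_a,0)$ act on it as
the adjoint of $(0,x_a)$, and vice versa. The operators $t^\pm$ for $M^h$ are the
adjoints of the operators $t^\mp$ for $M$. In particular $M^h$ has real exponents.
Since $\bar\hbar=-\hbar$, for real $z$ the coefficient of \eqref{e-kz} for $M^h$ is
minus the adjoint of the coefficient for $M$. Hence the solutions $f_\pm$ and the
operator $C_V$ for $M^h$ are the inverse adjoints of those for $M$.

A $G$-invariant scalar product on $M$ is a $G$-isomorphism $M\to M^h$. If it makes all
$c_V$ unitary, it is a morphism $\Psi M\to\Psi M^h$. By (ii) it is then a morphism in
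$\HH$, which says that $M$ is unitary.
\end{proof}

\section{Quantum Casimir Operators}\label{s-cas}

Let $\HH_0\subset\HH$ and $\ZZ_0\subset\ZZ$ be the full subcategories of finitely
generated modules annihilated by some power of $\m_1$ and of $\m_q$, respectively. We
show that $\Psi$ identifies them.

\begin{lemma}\label{l-real}
Every module in $\HH_0$ is admissible and has real exponents.
\end{lemma}

\begin{proof}
It suffices to treat $M=Q(V)/\m_1^jQ(V)$, which is admissible by (C1). We have
$M\cong(\UU(\g)/\m_1^j\UU(\g))\ot V$. Here the first copy of $\g$ acts by left
multiplication, while the second acts by minus right multiplication and on $V$. By
(C2), the centre of the enveloping algebra of either copy acts locally finitely and
with integral infinitesimal characters, both on $M$ and on $\g\ot M$. For each sign,
$2t^\pm$ is the quadratic Casimir operator of the corresponding copy on $\g\ot M$,
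minus those on $\g$ and on $M$. These three operators commute and have real
eigenvalues.
\end{proof}

\begin{lemma}\label{l-cas}
If $M\in\HH$ is admissible and $\m_1^jM=0$, then $\m_q^j\,\Psi M=0$.
\end{lemma}

\begin{proof}
Since $\Psi$ is exact, we may assume that $j=1$. Consider \eqref{e-kz2} on
$V^*\ot V\ot M$ for complex $x$ and $y$. Let $u\colon\C\to V^*\ot V$ be the morphism
which defines $\TrL_V$. We write $u$ also for $u\ot1$. By \eqref{e-cas} and
\eqref{e-mon} we have $z_V=u^*Ku$. Here $K$ is the monodromy of the solution at the
corner $(V^*V)M$ along the loop in which $y$ leaves $x$, goes round $i$, and returns.

Slide the base point of this loop along the diagonal $x=y$, through the left
half-plane, to $x=i-\delta$ with $\delta>0$ small. This conjugates $K$ by a parallel
transport of \eqref{e-kz} for the module $V^*\ot V$. Since $u$ is $G$-invariant, the
coefficients of that equation satisfy $t^\pm u=0$ and $u^*t^\pm=0$. So $u^*Ku$ does not
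change. Substituting $y=x+\delta\zeta$ we obtain $z_V=u^*K_\delta u$, where $K_\delta$
is the monodromy around $\zeta=1$ of the solution of
\[
\frac{\dd f}{\dd\zeta}=\hbar\Bigl(\frac{t_{12}}{\zeta}+\frac{t^+_{23}}{\zeta-1}
+\frac{\delta\,t^-_{23}}{2i+\delta(\zeta-1)}\Bigr)f
\]
which behaves like $\zeta^{\hbar t_{12}}$ at $0$. The rescaling also produces a
conjugation by $\delta^{\hbar t_{12}}$. We may omit it, because we can take $V$ simple,
and then $t_{12}$ is a scalar on the range of $u$.

Letting $\delta\to0$ gives $z_V=u^*K_0u$. The equation for $\delta=0$ has its
coefficients in the algebra
\[
\bigl(\End(V^*\ot V)\ot\UU(\g)/\m_1\UU(\g)\bigr)^G,
\]
which is finite dimensional by (C1). We can solve the equation in this algebra. Hence
$z_V$ acts as an element of $(\UU(\g)/\m_1\UU(\g))^G=\C$ which does not depend on $M$.
Taking $M=\C$ shows that this number is $\dim_qV$.
\end{proof}

\begin{proposition}\label{p-equiv}
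The functor $\Psi\colon\HH_0\to\ZZ_0$ is an equivalence. For $M\in\HH_0$ and all $k$
we have $\Ext^k_\ZZ(\one,\Psi M)\cong\Ext^k_\HH(\C,M)$.
\end{proposition}

\begin{proof}
(a) By the two lemmata and Proposition~\ref{p-sub}, $\Psi$ maps $\HH_0$ fully
faithfully to $\ZZ_0$, and its essential image is closed under quotients. Let
$M=Q(V)/\m_1^jQ(V)$. This module is generated by $V$. By
Proposition~\ref{p-sub}(i) the same is true for $\Psi M$. So there is a surjection
\[
P(V)/\m_q^jP(V)\longrightarrow\Psi M .
\]
The rings $\RR$ and $Z$ are polynomial in the same number of variables, so
$\dim\RR/\m_q^j=\dim Z/\m_1^j$. By (Q2) and (C1), every $V_\lambda$ has the same finite
multiplicity on both sides. The surjection is therefore bijective. Every object of
$\ZZ_0$ is a quotient of some $P(V)/\m_q^jP(V)$. Hence $\Psi$ is an equivalence.

(b) It remains to show that the Yoneda groups in $\ZZ_0$ and $\HH_0$ are those of $\ZZ$
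and $\HH$. We treat $\ZZ$; the proof for $\HH$ is the same. By (Q1), a finitely
generated module has a resolution by finitely generated projective modules. So we may
replace $\ZZ$ by the category of finitely generated modules, in which $\ZZ_0$ is a
Serre subcategory.

By \cite[Proposition~1.7.11]{KS} the inclusion of such a subcategory preserves all
$\Ext$ groups provided the following holds: for each monomorphism $N\to X$ with
$N\in\ZZ_0$ there is a morphism $X\to X'$ with $X'\in\ZZ_0$ which is injective on $N$.
Let $z\in\m_q$. Since $X$ is noetherian, $\ker z^j\cap z^jX=0$ for large $j$. So $N$
embeds in $X/z^jX$ for large $j$. Repeating this for finitely many generators of $\m_q$
gives $X'$.
\end{proof}

Now let $F\colon\CC\to\EE$ be a unitary tensor functor. Put
$B=\bigoplus_\lambda\Hom(FV_\lambda,\one)\ot V_\lambda$, so that
\begin{equation}\label{e-adj}
\Hom_G(X,B)\cong\Hom(FX,\one),\qquad X\in\CC .
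\end{equation}
By Frobenius reciprocity this gives natural isomorphisms
\begin{equation}\label{e-adj2}
\Hom_G(Y,V\ot B\ot W)\cong\Hom(FY,FV\ot FW).
\end{equation}
If $f\colon X\to B$ corresponds to $\xi$ and $g\colon Y\to V\ot X\ot W$, then
$(1\ot f\ot1)g$ corresponds to $(1\ot\xi\ot1)F(g)$. Let $c_V\colon V\ot B\to B\ot V$ be
the isomorphism which induces
\begin{equation}\label{e-cB}
\Hom_G(Y,V\ot B)\cong\Hom(FY,FV)\cong\Hom_G(Y,B\ot V).
\end{equation}
Under \eqref{e-adj2} both sides of \eqref{e-half} become the identity of
$\Hom(FY,FV\ot FW)$. So $B$ is an admissible Yetter--Drinfeld module. Since
$\beta_{B,V}(f\ot1)=(1\ot f)\beta_{X,V}$, its Casimir operators \eqref{e-cas}
correspond under \eqref{e-adj} to the operators \eqref{e-zxi}.

\begin{lemma}\label{l-B}
{\rm(i)} We have $H^k(F)\cong\Ext^k_\ZZ(\one,B)$. The map $H^k(\id_\CC)\to H^k(F)$ is
induced by the embedding $\one\to B$ which corresponds to $\id_\one$.

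{\rm(ii)} If $F$ is tracial, then $B$ is unitary.
\end{lemma}

\begin{proof}
(i) Compare \cite{GHS,FGS}. The bar complex $\cdots\to P^2(\one)\to P(\one)\to\one$ of
the adjunction splits as a complex of $G$-modules. So it is a projective resolution in
$\ZZ$. The space $\Hom_\ZZ(P^{k+1}(\one),B)=\Hom_G(P^k(\one),B)$ consists of the natural
families
\[
f\colon X_1\ot\cdots\ot X_k\to B\ot X_1\ot\cdots\ot X_k .
\]
By \eqref{e-adj2} this space is $C^k(F)$. The first coface of $f$ is
$(c_{X_0}\ot1)(1\ot f)$, which by \eqref{e-cB} corresponds to $1\ot f$. The middle
cofaces merge two adjacent arguments, and the last one is $f\ot1$. Their alternating
sum is the differential of $C^k(F)$. For $F=\id_\CC$ we have $B=\one$, and the second
assertion follows from the explicit form of \eqref{e-adj2}.

(ii) Choose the invariant scalar product on $B$ so that \eqref{e-adj} is isometric.
Here the squared norm of $f\in\Hom_G(X,B)$ is the categorical trace of $f^*f$, and that
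of $\xi$ is $\tau(\xi\xi^*)$. Frobenius reciprocity in $\CC$ is isometric for such trace
norms. Let $\varphi\in\Hom(FY,FV)$. The two morphisms corresponding to $\varphi$ in
\eqref{e-cB} then have the squared norms $\tau(\TrL_{FV}(\varphi\varphi^*))$ and
$\tau(\TrR_{FV}(\varphi\varphi^*))$. These are equal by \eqref{e-tracial}. So $c_V$ is
unitary.
\end{proof}

\subsection*{Proof of Theorem~\ref{t-hodge}}
By Lemma~\ref{l-B}(ii) we have $B=\bigoplus_jB_j$ with simple unitary modules $B_j$. In
particular $\one$ is a direct summand of $B$. Together with Lemma~\ref{l-B}(i) this
proves (c).

Since $\one$ has a resolution by finitely generated projective modules,
\[
H^k(F)\cong\bigoplus_j\Ext^k_\ZZ(\one,B_j).
\]
By Schur's lemma $\RR$ acts on $B_j$ by a character. The actions of $\RR$ on
$\Ext^k_\ZZ(\one,B_j)$ through the two arguments coincide. So this group is zero unless
$\m_qB_j=0$.

Suppose that $\m_qB_j=0$. By Proposition~\ref{p-equiv} we have $B_j\cong\Psi M_j$ for a
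simple module $M_j\in\HH_0$, and $\Ext^k_\ZZ(\one,B_j)\cong\Ext^k_\HH(\C,M_j)$. By
Proposition~\ref{p-sub}(iii), $M_j$ is unitary. The quadratic Casimir element of the
first copy of $\g$ acts by zero. That of the second copy is its adjoint, so it acts by
zero as well. Now (C3) gives
\[
H^k(F)\cong\Hom_G(\Lambda^k\g,B^0),\qquad B^0=\{b\in B\mid\m_qb=0\}.
\]
Under \eqref{e-adj} the right hand side is the common kernel of the operators
$z_{U_\alpha}-\dim_qU_\alpha$ on $\Omega^k(F)$. This is the kernel of $L$, and (a) is
proved.

Let $m_I$ be the number of indices $j$ with $M_j\cong A_I$. Then (C4) gives
\eqref{e-mats}. Since $A_I$ contains $V_{\mu_I}$, it also gives the bound for $m_I$.
For $k<n(G)$ only $I=\Pi$ contributes, and $m_\Pi=\dim H^0(F)$. This proves (b). \qed

\section{Proof of Theorem~\ref{t-rigid}}\label{s-proof}

A tensor structure on a functor from $\CC$ consists of infinitely many isomorphisms. We
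first reduce these data to finitely many. In this section $\CC$ is realised as the
strict category of representations of $G_q$, and $\EE$ is taken to be strict.

\subsection*{The scheme of tensor functors}
Let $\CC_U$ be the category with objects $U^{\ot a}$, $a\ge0$, and all intertwiners
between them. Its completion by direct sums and subobjects is $\CC$.

\begin{lemma}\label{l-fg}
There is a number $s$ such that $\CC_U$ is generated, as a linear tensor category, by
the morphisms $U^{\ot a}\to U^{\ot b}$ with $a,b\le s$.
\end{lemma}

\begin{proof}
By \cite[I.8.17 and I.8.18]{BG} the algebra $\OO(G_q)$ has finitely many generators
which satisfy a finite system of triangular quadratic relations, and every algebra with
such generators is noetherian. So $\OO(G_q)$ is a quotient of a finitely presented
noetherian algebra. Hence it is finitely presented.

For $s\ge2$ let $\CC_s\subseteq\CC_U$ be the subcategory generated by the morphisms in
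the statement. It is closed under adjoints. Since $U$ is self-conjugate, it contains
solutions of the conjugate equations. Let $\mathcal A_s$ be the algebra generated by the
entries of a matrix $\mathbf u$, subject to
$f\mathbf u^{\ot a}=\mathbf u^{\ot b}f$ for all $f\colon U^{\ot a}\to U^{\ot b}$ with
$a,b\le s$. By Tannaka--Krein duality \cite{Wo}, $\mathcal A_s$ is the Hopf algebra of a
compact quantum group, and the intertwiners between the tensor powers of $\mathbf u$ are
exactly the morphisms of $\CC_s$.

The algebra $\OO(G_q)$ is the direct limit of the surjections
$\mathcal A_s\to\mathcal A_{s+1}$. Being finitely presented, it equals $\mathcal A_s$
for some $s$. For this $s$ we have $\CC_s=\CC_U$.
\end{proof}

Fix $E\in\EE$. To a commutative algebra $R$ we assign the set of strict linear tensor
functors $\CC_U\to\EE\ot R$ with $U\mapsto E$. By Lemma~\ref{l-fg} such a functor is
determined by its values on finitely many morphisms. The relations of $\CC_U$ impose
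polynomial equations on these values. So this assignment is an affine scheme $\XX_E$ of
finite type.

The algebraic group $\Aut(E)$ of invertible endomorphisms of $E$ acts on $\XX_E$. Its
orbits on complex points are the monoidal isomorphism classes of tensor functors
$F\colon\CC\to\EE$ with $FU\cong E$.

\subsection*{Rigidity and finiteness}
(a) The assumption on $G$ means that $n(G)\ge3$. Since $H^1(G)=H^2(G)=0$,
Theorem~\ref{t-hodge}(b) gives $H^1(F)=H^2(F)=0$.

Let $E=FU$. A tangent vector to $\XX_E$ at $F$ is a tensor functor
$\CC_U\to\EE\ot\C[\eps]$, $\eps^2=0$, which reduces to $F$. Any two lifts of an
idempotent are conjugate by an element congruent to $1$ modulo $\eps$. So this functor
extends to $\CC$. Because $\CC$ is semisimple, the underlying linear functor of the
extension can be identified with $F$ by an isomorphism congruent to the identity. Its
tensor structure is then that of $F$ multiplied by $1+\eps f$, where $f\in C^2(F)$ and
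$\dd f=0$.

Since $H^2(F)=0$, the cocycle $f$ is a coboundary. So the extension is monoidally
isomorphic to $F$ by an isomorphism congruent to the identity. The component of this
isomorphism at $U$ shows that the given vector is tangent to the orbit of $F$.

Thus the tangent space of $\XX_E$ at $F$ has the dimension of the orbit. Hence $\XX_E$
is smooth along the orbit, and the orbit is open. A noetherian space has no infinite
family of disjoint nonempty open sets. So there are only finitely many open orbits.
Finally, the unitary part of a monoidal isomorphism between unitary tensor functors is
again monoidal. This proves (a).

(b) Here $\EE$ is the category of $n\times n$ matrices of finite dimensional Hilbert
spaces. The images of the standard solutions for $U$ have norm $(\dim_qU)^{1/2}$. Their
components solve the conjugate equations for each entry of the matrix $FU$. So each
entry has dimension at most $\dim_qU$. There are thus finitely many possibilities for
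$FU$, and (a) applies.

(c) These quantum groups come from tracial fibre functors, for which
$\dim FU=\dim_qU$. So (a) gives their finiteness.

If one of them exists, then $\dim_qU$ is an integer, and hence $q$ is algebraic. Then
$\CC_U$ and $\XX_E$ are defined over $\overline{\mathbb Q}$. The open orbit of $F$
contains a point with algebraic coordinates. The finitely many intertwining relations
given by this point define the Hopf algebra $\OO(\mathbb G)$ over a number field.

Now consider a bialgebra structure on $\OO(\mathbb G)\ot\C[\eps]$ which reduces to the
given one. A direct sum of matrix coalgebras has no nontrivial deformations, and neither
have its comodules. So we may assume that the coalgebra structure is undeformed.
Moreover, the coaction on $FV_\lambda\ot FV_\mu$ defined by the new product is conjugate
to the old one by an operator $1+\eps f_{\lambda,\mu}$. In terms of convolution the new
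product is therefore
\[
m_f=(1+\eps f)*m*(1-\eps f),\qquad f\in C^2(F),
\]
where $m$ is the old product.

Associativity of $m_f$ says that all components of $\dd f$ are comodule maps. Hence
$\dd f$ is a cocycle of the subcomplex $C^\bullet(\id_\CC)$ of $C^\bullet(F)$, and its
class in $H^3(F)$ is zero. By Theorem~\ref{t-hodge}(c) we have $\dd f=\dd f_0$ with
$f_0\in C^2(\id_\CC)$. The components of $f_0$ are comodule maps, so $m_f=m_{f-f_0}$. By
(a) we have $f-f_0=\dd g$ with $g\in\OO(\mathbb G)^*$. Consequently $m_f$ is obtained
from $m$ by transport along the coalgebra automorphism given by conjugation with
$1+\eps g$. So the deformation is trivial. \qed

\subsection*{Proof of Corollary~\ref{c-sun}}
By \cite{KW,Jor}, a rigid C*-tensor category with the fusion rules of $\mathrm{SU}(N)$ is
unitarily equivalent to a twist of $\Rep\mathrm{SU}_q(N)$, $0<q\le1$. The twist multiplies
the associator by a $3$-cocycle $\omega$ on the grading group $\mathbb Z/N$, and there are
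$N$ classes of such cocycles.

Let $\mathbb G$ be as in the corollary, and let $F'$ be its fibre functor on the twisted
category. Since $\mathbb G$ is of Kac type, $n=(q^N-q^{-N})/(q-q^{-1})$. This determines
$q$, and $n>N$ gives $q\ne1$.

Let $\EE$ be the category of $\mathbb Z/N$-graded finite dimensional Hilbert spaces with
associator $\omega^{-1}$. Placing $F'V_\lambda$ in the degree of $V_\lambda$ defines a
unitary tensor functor $F\colon\Rep\mathrm{SU}_q(N)\to\EE$, whose isomorphism class
determines that of $F'$. It preserves intrinsic dimensions, so it is tracial. The object
$FU$ is determined by $q$. Since $N\ge4$, Theorem~\ref{t-rigid}(a) leaves finitely many
possibilities for each $\omega$. \qed

\end{document}
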